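\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\la}{\longrightarrow}

\begin{document}
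\title{A numerical criterion for the hyperbolicity of general divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Kobayashi's hyperbolicity conjectures and Debarre's ampleness conjecture hold for every polarization that has large degree on all curves and dominates a large multiple of the canonical class. The constants depend only on the dimension, and the polarization may be primitive.
\end{abstract}

\section{Introduction.}

A basic problem in complex geometry is to decide how positive a linear system must be for its general member to be hyperbolic. Kobayashi \cite{kob} conjectured that a general hypersurface of large degree in $\PP^n$ is hyperbolic, and that so is its complement. Debarre \cite{deb} conjectured that the intersection of at least $n/2$ such hypersurfaces has ample cotangent bundle.

The compact case of Kobayashi's conjecture is due to Siu \cite{siu} and Brotbek \cite{bro}, and Brotbek treats the systems $|dA|$, for $A$ ample and $d\gg0$, on any smooth projective variety. Brotbek and Deng \cite{brde} obtained the statement on complements for $A$ very ample and $d\ge (n+2)^{n+3}(n+1)^{n+3}$. B\'erczi and Kirwan \cite{bk} found polynomial bounds in projective space, and \cite{kh}, \cite{ec} are recent works on the sharp degrees there. Debarre's conjecture was proved by Brotbek--Darondeau \cite{bd} and Xie \cite{xie}, and it also holds for high multiples of a very ample divisor on any smooth projective variety (cf. \cite{bd}, \cite{xie2}).

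In all of these theorems the linear system is a high multiple of another one, and the proofs depend on this: they use equations of Fermat type, or vector fields built from the coordinates of a projective space. They give no information when $L$ generates the Picard group, however positive $L$ may be. On the other hand the theorems of Reider and Angehrn--Siu deduce freeness and separation of points from intersection numbers alone. One is led to ask whether the hyperbolicity of the general member of $|L|$ is also forced by intersection numbers. We show that it is.

\begin{thm}\label{main}
For every $n\ge2$ there are positive integers $a_n$ and $b_n$ with the following property. Let $X$ be a smooth complex projective variety of dimension $n$ and let $L$ be an ample divisor on $X$ such that
$$
L-a_nK_X\ \text{ is nef}\qquad\text{and}\qquad L\cdot C\ge b_n\ \text{ for every curve } C\subset X.
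$$
Then a general $Y\in|L|$ is smooth and Kobayashi hyperbolic, and $X\setminus Y$ is complete hyperbolic and hyperbolically embedded in $X$.
\end{thm}

\begin{thm}\label{cot}
Let $X$ and $L$ be as in Theorem \ref{main} and let $n/2\le c<n$. Then the intersection of $c$ general members of $|L|$ has ample cotangent bundle.
\end{thm}

Here \emph{general} refers to a dense Zariski open set. When $-K_X$ is nef, for instance on Fano, Calabi--Yau and abelian varieties, the first hypothesis is automatic and only the degrees of curves matter. Thus the complement of a general curve in $|L|$ is hyperbolic on every K3 surface with Picard group $\mathbb{Z}L$ and $L^2\ge b_2$. Likewise, on a hyperk\"ahler manifold with Picard group $\mathbb{Z}L$ the degree of a curve is at least the Beauville--Bogomolov square of $L$ divided by the divisibility of $L$, and both theorems apply as soon as this ratio reaches $b_n$.

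Neither hypothesis can be omitted. The second is needed already on $\PP^n$. Without the first, $|L|$ may be empty, as one sees on a product of curves of large genus. The constants can be read off from the proof, but they are enormous and do not improve the known degree bounds in $\PP^n$. In particular we do not reach the adjoint systems $|K_X+mA|$, whose algebraic hyperbolicity was conjectured by Moraga and Yeong \cite{my}.

The proof has two parts. In the first we show that the diagonal of $X\times X$ has large Seshadri constant with respect to $L$, as it would if $L$ were a high multiple of a very ample divisor. Given two points of $X$ moving in a one-parameter family, Siegel's lemma produces a family of divisors of small height with high multiplicity at both. Because all subvarieties have large degree, a non-klt centre of positive dimension would impose too many conditions, so the centres are isolated. Positivity of direct images along the centres, used as in Kawamata's subadjunction \cite{kaw}, then bounds the number of times the two points meet. The height estimate involves the Seshadri constant we are trying to bound, and we conclude because the resulting inequality improves itself. A bootstrap of this kind goes back to Demailly \cite{dem}.

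In the second part we follow the variational method of Voisin \cite{voi} and Siu \cite{siu}: we produce a differential equation by the algebraic Morse inequality, as in \cite{dmr}, and differentiate it with respect to the equation of $Y$. Global vector fields are not available, and slopes of vector bundles on curves take their place. The number of derivatives needed is controlled by restricting to a subsystem of $|L|$ of bounded dimension. As in \cite{bro} and \cite{brde}, the outcome is the ampleness of a line bundle built from Wronskians, which is a Zariski open condition and excludes entire curves. The known cases of the conjectures are not used.

\section{Preliminaries.}

\subsection{Notation.}

The ground field is $\C$ and varieties are irreducible. When no confusion can arise we use the same letter for a divisor or a bundle and for its pull back. For a morphism $\gamma$ from a smooth projective curve $C$ we write $D\cdot C=\deg\gamma^*D$. The extreme Harder--Narasimhan slopes of a bundle on $C$ are denoted by $\mu_{\min}$ and $\mu_{\max}$. Both are multiplied by $j$ on passing to the $j$-th symmetric power.

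Let $\cE$ be a vector bundle and $D$ an $\mathbb{R}$-Cartier divisor on a projective variety. We write
$$
\cE\ge D
$$
if $\mu_{\min}(\gamma^*\cE)\ge D\cdot C$ for all $\gamma$, that is, if the twisted bundle $\cE\langle-D\rangle$ is nef. This property passes to quotients and extensions.

For a divisor $L$ on a smooth variety $X$, the bundle $\cP^k(L)$ of $k$-jets of sections of $L$ is filtered with quotients $S^j\Omega_X\otimes\cO_X(L)$, $0\le j\le k$. If $\Gamma\subset X\times C$ is the graph of $\gamma:C\la X$ and $p$ is the projection to $C$, then $\gamma^*\cP^k(L)=p_*(\cO(L)\otimes\cO/\cI_\Gamma^{k+1})$.

\subsection{Positivity.}

The first part of the next theorem is the algebraic Morse inequality (\cite{laz}, Theorem 2.2.15). The second follows from the theorem of Fulton and Lazarsfeld (\cite{laz}, Section 8.3), since $c_i$ and $c_1^i-c_i$ are non-negative combinations of Schur polynomials.

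\begin{thm}\label{morse}
Let $Z$ be a projective variety of dimension $d$.
\begin{enumerate}
\item If $A$ and $B$ are nef $\Q$-Cartier divisors with $A^d>d\,A^{d-1}\cdot B$, then $A-B$ is big.
\item If $\cE$ is a nef $\Q$-twisted bundle and $\alpha$ is a product of $d-i$ nef classes, then $0\le c_i(\cE)\cdot\alpha\le c_1(\cE)^i\cdot\alpha$.
\end{enumerate}
\end{thm}

Put $\beta(n,R)=\frac12n(n+2R-1)+1$.

\begin{thm}[Angehrn--Siu \cite{as}]\label{as}
Let $A$ be an ample divisor on a smooth projective variety $X$ of dimension $n$. If $A^d\cdot Z\ge\beta(n,R)^d$ for every subvariety $Z$ of dimension $d\ge1$, then the sections of $K_X+A$ take arbitrary values at any $R$ distinct points.
\end{thm}

We also use two facts on Seshadri constants (cf. \cite{laz}, Example 5.1.18 and Proposition 5.1.19).

\begin{lem}\label{sesh}
Let $A$ be an ample divisor on a smooth projective variety $X$ of dimension $n$ and let $x\in X$. If $|A|$ is free then $\varepsilon(A,x)\ge1$. If $\varepsilon(A,x)>n+k$ then $K_X+A$ separates $k$-jets at $x$.
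\end{lem}

\subsection{Multiplier ideals and direct images.}

Let $\fa$ be a non-zero ideal sheaf on a smooth variety $T$, let $\nu:T'\la T$ be a log resolution with $\fa\cO_{T'}=\cO_{T'}(-G)$, and let $c>0$ be rational. The multiplier ideal is $\cJ(\fa^c)=\nu_*\cO_{T'}(K_{T'/T}-\lfloor cG\rfloor)$. It is trivial at every point $x$ with $c\cdot\ord_x\fa<1$. If $\Gamma\subset T$ is smooth of codimension $n$ and $c\cdot\ord_\Gamma\fa\ge n+1$, then $\cJ(\fa^c)\subset\cI_\Gamma^2$ (cf. \cite{laz}, Sections 9.3 and 9.5).

We need the Fujita--Kawamata semipositivity theorem in the following form.

\begin{thm}\label{semi}
Let $f:E\la C$ be a surjective morphism from a smooth projective variety to a smooth curve and let $N$ be a divisor on $E$. Suppose that
$$
N\equiv B+A+f^*D
$$
for $\Q$-divisors $B$, $A$ and $D$, where $B$ has simple normal crossing support and coefficients in $[0,1)$, and $A$ is ample. Then every non-zero quotient bundle of $f_*\cO_E(K_{E/C}+N)$ has slope greater than $\deg D-1$.
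\end{thm}

Indeed, if $D'$ is an integral divisor of degree $\lfloor\deg D\rfloor$, then $N-f^*D'$ carries a semipositive singular metric with trivial multiplier ideal, so that $f_*\cO_E(K_{E/C}+N-f^*D')$ is nef (cf. \cite{pt}, or \cite{hps}, Theorem 21.1). We apply this to families of isolated non-klt centres.

\begin{lem}\label{jump}
Let $X$ be a smooth projective variety, $C$ a smooth projective curve and $p:X\times C\la C$ the projection. Let $M$ be an ample divisor on $X\times C$ and $\fa\ne0$ an ideal with $\fa\otimes\cO(M)$ globally generated. Suppose that the subscheme defined by $\cJ(\fa^c)$ is finite over $C$ and contains a closed subscheme $Z$, flat of degree $k$ over $C$, whose support is a union of sections $\Gamma_i$. Then
$$
\deg p_*\cO_Z\ \ge\ -k\Big(1+\max_i\,(K_X+2cM)\cdot\Gamma_i\Big).
$$
\end{lem}

\begin{proof}
Put $T=X\times C$ and take $\nu$ and $G$ as above, with $\nu$ a composition of blow ups. The divisor $\nu^*M-G$ is nef. By adding a small effective $\Q$-divisor to $cG$ we get a divisor $\Phi$ with simple normal crossing support such that $\lfloor\Phi\rfloor=\lfloor cG\rfloor$ and $2c\,\nu^*M-\Phi$ is ample. If its coefficients are chosen generically, then for each $t\in(0,1]$ at most one component of $t\Phi$ has an integral coefficient. The ideals
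$$
\cJ_t=\nu_*\cO_{T'}(K_{T'/T}-\lfloor t\Phi\rfloor),\qquad 0\le t\le1,
$$
decrease from $\cO_T$ to $\cJ(\fa^c)$ in finitely many steps. Let $t$ be a value at which a component $E$ of $t\Phi$ has an integral coefficient. Since $-t\Phi$ is $\nu$-ample, relative Kawamata--Viehweg vanishing gives
$$
\cJ_{t-\epsilon}/\cJ_t=\nu_*\cO_E\big(K_E-(\nu^*K_T+\lfloor t\Phi\rfloor)_{|E}\big)\qquad(0<\epsilon\ll1).
$$
This sheaf is zero or has support $\nu(E)$, and its support is finite over $C$.

Suppose that $\nu(E)=\Gamma_i$ and let $f:E\la C$ be the induced map. Then $p_*(\cJ_{t-\epsilon}/\cJ_t)=f_*\cO_E(K_{E/C}+N)$, where
$$
N\equiv\{t\Phi\}_{|E}+t(2c\,\nu^*M-\Phi)_{|E}-f^*\big((K_X+2tcM)_{|\Gamma_i}\big).
$$
By Theorem \ref{semi} all quotient bundles of this direct image have slope at least $-1-(K_X+2cM)\cdot\Gamma_i$.

Now filter $p_*\cO_Z$ by the images of the $\cJ_t$ in $\cO_Z$. The last term is zero. Each graded piece is either a torsion sheaf, and so has non-negative degree, or a quotient of one of the direct images just considered. Adding up the degrees proves the lemma.
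\end{proof}

\subsection{Entire curves.}

An entire curve is a non-constant holomorphic map from $\C$.

\begin{thm}[Brody \cite{brody}, Green \cite{green}]\label{green}
Let $Y$ be a smooth irreducible divisor in a smooth projective variety $X$. If neither $Y$ nor $X\setminus Y$ contains an entire curve, then $Y$ is Kobayashi hyperbolic, and $X\setminus Y$ is complete hyperbolic and hyperbolically embedded in $X$.
\end{thm}

We refer to \cite{nw} for the following facts. Let $f$ be a holomorphic map from $\C$ to a projective scheme. The characteristic function $T_f(r,D)$, $r\ge1$, is defined up to $O(1)$. It is additive and functorial in $D$, and bounded below when $D$ is ample. If $f$ is a map to projective space given by entire functions $g_i$, then
\begin{equation}\label{cartan}
T_f(r,\cO(1))\le\frac1{2\pi}\int_0^{2\pi}\log\max_i|g_i(re^{\sqrt{-1}\theta})|\,d\theta+O(1),
\end{equation}
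with equality if the $g_i$ have no common zero. If $f$ is not rational, then $\log r=o(T_f(r,\cO(1)))$. Finally, the lemma on the logarithmic derivative says that for a meromorphic function $h\ne0$ the mean of $\log^+|h^{(i)}/h|$ over the circle of radius $r$ is $O(\log^+T_h(r)+\log r)$, outside a set of $r$ of finite measure.

\section{Proof of Theorem \ref{main}.}

Throughout this section $X$ is a smooth projective variety of dimension $n\ge2$ and $L$ is an ample divisor. We denote by $B$ the blow up of $X\times X$ along the diagonal, by $\Delta$ the exceptional divisor, and by $L_1$, $L_2$ the pull backs of $L$ from the two factors. We begin with the positivity of the diagonal.

\begin{prop}\label{diag}
Let $\delta$ be the inverse of a positive integer and put $a=16/\delta$. There is an integer $b=b(n,\delta)$ such that, if $L-aK_X$ is nef and $L\cdot C\ge b$ for every curve $C\subset X$, then $\delta(L_1+L_2)-\Delta$ is nef.
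\end{prop}

\begin{proof}
Define
$$
\rho=(n+1)a,\qquad \lambda=1+2(\delta^{-1}+2n\rho),\qquad R=2^{n+1}\lambda\rho^n+1,
$$
and $b=\big(2(n^2+1)\beta(n,R)\big)^n$. Note that $\frac12L-K_X$ is nef, because $a\ge2$.

\begin{claim}\label{many}
Let $y_1,\dots,y_R\in X$ be distinct points and let $j>n$. The sections of $2jL$ that vanish to order at least $2j$ at every $y_i$ form a subspace of codimension at least $R\binom{j-1}{n}$.
\end{claim}

\emph{Proof of the Claim.} Theorem \ref{as}, applied to $(n^2+1)L-K_X$ and one point, shows that $|(n^2+1)L|$ is free. Cutting a $d$-dimensional subvariety $Z$ by $d-1$ general members of this system we get a non-zero effective $1$-cycle, so $(n^2+1)^{d-1}L^d\cdot Z\ge b$. Hence
$$
(L-K_X)^d\cdot Z\ge2^{-d}L^d\cdot Z\ge\beta(n,R)^d.
$$
By Theorem \ref{as} again, $|L|$ is free, and for each $i$ there is a section $\sigma_i$ of $L$ that does not vanish at $y_i$ and vanishes at the other points. Lemma \ref{sesh} gives $\varepsilon(jL-K_X,y_i)\ge j-\frac12$, so $jL$ separates $(j-n-1)$-jets at $y_i$. Multiplying by $\sigma_i^j$ we see that $2jL$ separates $(j-n-1)$-jets at all the $y_i$ simultaneously. This proves the Claim.

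\medskip

Let $\tau$ be the infimum of the positive numbers $t$ for which $t(L_1+L_2)-\Delta$ is nef. We assume that $\tau>\delta$ and derive a contradiction. Restricting the nef class $\tau(L_1+L_2)-\Delta$ to $\Delta=\PP(\Omega_X)$ we get $\Omega_X\ge-2\tau L$. Therefore, for every $\gamma:C\la X$,
\begin{equation}\label{mumax}
\mu_{\max}(\gamma^*\Omega_X)\le\Big(\frac1a+2(n-1)\tau\Big)L\cdot C\le2n\tau\,L\cdot C.
\end{equation}

Take a morphism from a smooth projective curve $C$ to $B$. Let $\gamma_1,\gamma_2:C\la X$ be its components, let $\Gamma_1,\Gamma_2\subset X\times C$ be their graphs, and put $\ell=(L_1+L_2)\cdot C$. We want to bound $\Delta\cdot C$ from above. If $\ell=0$ then $\Delta\cdot C\le0$, so assume that $\ell>0$.

For a large even integer $m$ let $\cS$ be the kernel of
$$
H^0(X,\cO_X(mL))\otimes\cO_C\la\gamma_1^*\cP^{\rho m-1}(mL)\oplus\gamma_2^*\cP^{\rho m-1}(mL).
$$
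The target has rank $r_m=2\binom{\rho m+n-1}{n}$, and by (\ref{mumax}) its maximal slope is at most $m\ell(1+2n\tau\rho)$. So $\cS$ is a subbundle of corank at most $r_m$, and
$$
\deg\cS\ge-r_m\,m\ell(1+2n\tau\rho).
$$
Let $\cS'\subset\cS$ be the part of the Harder--Narasimhan filtration with slopes at least $-m\tau\ell/2$. As $\cS'$ is contained in a trivial bundle, $\deg\cS'\le0$. Thus
$$
\deg\cS\le\deg(\cS/\cS')\le-\frac{m\tau\ell}{2}\rk(\cS/\cS').
$$
Since $\tau>\delta$, it follows that $\cS'$ has corank at most $\lambda r_m$ in the trivial bundle. By the choice of $R$, for $m\gg0$ we have
\begin{equation}\label{count}
\lambda r_m<R\binom{m/2-1}{n}.
\end{equation}
In particular $\cS'\ne0$, by Claim \ref{many}.

Let $N$ be a divisor on $C$ of degree $\lfloor m\tau\ell\rfloor$. For $m\gg0$ the minimal slope of $\cS'(N)$ exceeds twice the genus of $C$, so this bundle is globally generated. Its global sections are sections of the ample divisor $M=mL+N$ on $X\times C$. Let $\fa$ be their base ideal and put $c=1/(am)$.

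If $\cJ(\fa^c)$ is non-trivial at a point $(y,t)$, then $\fa$ has order at least $am\ge m$ there. So every section in the fibre $\cS'_t\subset H^0(X,\cO_X(mL))$ vanishes to order at least $m$ at $y$. By Claim \ref{many} and (\ref{count}), for each $t$ there are fewer than $R$ such points $y$. Hence $\cJ(\fa^c)$ defines a subscheme that is finite over $C$. Moreover $c\cdot\ord_{\Gamma_i}\fa\ge c\rho m=n+1$, so that
$$
\cJ(\fa^c)\subset\cI_{\Gamma_1}^2\cap\cI_{\Gamma_2}^2.
$$

The morphism $C\la B$ determines a flat family $Z\subset X\times C$ of subschemes of length two, supported on $\Gamma_1\cup\Gamma_2$, with an exact sequence
$$
0\la\cO_C(-\Delta)\la p_*\cO_Z\la\cO_C\la0.
$$
The ideal of $Z$ contains $\cI_{\Gamma_1}^2\cap\cI_{\Gamma_2}^2$, so Lemma \ref{jump} applies. We have $K_X\cdot\Gamma_i\le\ell/a$ and $2cM\cdot\Gamma_i\le2(1+\tau)\ell/a$. Using $\delta\le1$ and $\delta<\tau$ we obtain
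$$
\Delta\cdot C\le2+\frac{2(3+2\tau)}{a}\,\ell\le2+\frac58\tau\ell.
$$
The same inequality holds for every finite cover of $C$. Letting the degree of the cover tend to infinity we get $\Delta\cdot C\le\frac58\tau\ell$. So $\frac58\tau(L_1+L_2)-\Delta$ is nef, contrary to the definition of $\tau$.
\end{proof}

We use the proposition through its consequences for jets.

\begin{lem}\label{jets}
In the situation of Proposition \ref{diag}, assume that $\delta<1/(4n)$ and let $1\le k\le n$. Then evaluation of jets gives an exact sequence
$$
0\la\cM_k\la H^0(X,\cO_X(L))\otimes\cO_X\la\cP^k(L)\la0,
$$
and we have $\cP^k(L)\ge(1-2n\delta)L$ and $\cM_k\ge-2n\delta L$.
\end{lem}

\begin{proof}
Restricting $\delta(L_1+L_2)-\Delta$ to the fibres of a projection $B\la X$ we get $\varepsilon(L,x)\ge1/\delta$ for all $x$. So $\varepsilon(L-K_X,x)>2n$, and the evaluation map is onto by Lemma \ref{sesh}. Restricting to $\Delta$ we get $\Omega_X\ge-2\delta L$, which gives the bound for $\cP^k(L)$.

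Given $\gamma:C\la X$, let $T'$ be the blow up of $X\times C$ along the graph, with exceptional divisor $E$, and let $f:T'\la C$ be the projection. Then
$$
\gamma^*\cM_k=f_*\cO_{T'}(L-(k+1)E)=f_*\cO_{T'}(K_{T'/C}+N),
$$
where $N=L-K_X-(n+k)E$. Since $T'$ maps to $B$, the divisor $D=\delta(L+f^*\gamma^*L)-E$ is nef. It is also ample over $X\times C$. For a point $t\in C$ we have
$$
N+f^*\big((n+k)\delta\,\gamma^*L+t\big)=(n+k)D+\big((1-(n+k)\delta)L-K_X\big)+f^*t.
$$
The last two terms add up to the pull back of an ample $\Q$-divisor on $X\times C$, so the right hand side is ample. Theorem \ref{semi} gives $\mu_{\min}(\gamma^*\cM_k)\ge-2n\delta\,L\cdot C-2$. As before, the constant disappears on passing to covers of $C$.
\end{proof}

We turn to the variational argument, which works for any vector bundle. Let $\cE$ be a bundle of rank at least $n$ on $X$, with an exact sequence
$$
0\la\cM\la V\otimes\cO_X\la\cE\la0,
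$$
where $V$ is a finite dimensional vector space. Let $\Fl\la X$ be the bundle of flags of quotients
$$
\cE\twoheadrightarrow\cQ_n\twoheadrightarrow\dots\twoheadrightarrow\cQ_1\twoheadrightarrow\cQ_0=0,\qquad\rk\cQ_j=j.
$$
For $s\in V$ let $\Fl_s\subset\Fl$ be the zero locus of the image of $s$ in $\cQ_n$.

\begin{prop}\label{flag}
There is a positive integer $q=q(n,e)$ with the following property. Suppose that $\rk\cE\le e$ and that $H$ is an ample $\Q$-divisor on $X$ such that
$$
\cE\ge(1+\epsilon)H\ \text{ for some }\epsilon>0,\qquad\cM\ge-\frac1{2q}H.
$$
Put $F=\sum_{j=1}^n(c_1(\cQ_j)-jH)$. Then $5qF-H$ is ample on $\Fl_s$ for general $s\in V$.
\end{prop}

\begin{proof}
We have $\dim\Fl\le N_0=n(e+1)$, and we take
$$
q=(2N_0+n)\,3^{2N_0+n}+1.
$$
Each class $F_j=c_1(\cQ_j)-jH$ is nef. The class $F$ is ample over $X$ and $F-\epsilon H$ is nef, so $F$ is ample. Ampleness is a Zariski open condition in proper families, so it is enough to find one $s$ for which $4qF-H$ is nef on $\Fl_s$.

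Suppose that there is none. Curves on $\Fl$ form countably many families. Hence there is an irreducible family of smooth projective curves $C$, each equipped with an element $s\in V$ and a morphism $C\la\Fl_s$, such that the elements $s$ fill a dense subset of $V$ and
\begin{equation}\label{bad}
(4qF-H)\cdot C<0.
\end{equation}
Let $\cW\subset\Fl\times V$ be the closure of the locus swept out by these curves, and let $\Sigma\subset\Fl$ be the closure of its projection. Put $N=\dim\Sigma\ge1$ and
$$
e_i=H^i\cdot F^{N-i}\cdot\Sigma,\qquad0\le i\le N.
$$
Choose $r$ so that $e_r$ is maximal. Then $e_r\ge e_0>0$, and $r\le n$ because $H$ comes from $X$. Let $\cK$ be the kernel of $V\otimes\cO_\Sigma\la\cQ_r$ and let $\cY\subset\Sigma\times V$ be its total space, which contains $\cW$. For sufficiently divisible $m$ denote by $\cL_m$ the line bundle $\cO(m(qF-H))$.

\begin{claim}\label{order}
There are an integer $m>0$, a section $\omega\in H^0(\cY,\cL_m)$ and a point $(z',s')\in\cW$ such that the polynomial $\omega(z',\cdot)$ on the vector space $\cK_{z'}$ vanishes to order at most $mq$ at $s'$.
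\end{claim}

\emph{Proof of the Claim.} For each $m$ there is a dense open set $V_m\subset V$ over which the proper morphism $\cY\la V$ is flat and the direct image of $\cL_m$ commutes with base change. Choose a point $(z,s)\in\cW$ such that $s\ne0$ lies in every $V_m$, the variety $\Sigma$ is smooth at $z$, and both projections $\cW\la\Sigma$ and $\cW\la V$ are smooth at $(z,s)$. Since $\dim\cW\ge\dim V$, the fibre $\cW_z\subset V$ has codimension at most $N$ at $s$.

Let $U\subset V$ be a general linear subspace through $s$ of dimension
$$
u+1=\min\{\dim V,\ N+n+1\}.
$$
Then $U$ generates $\cQ_r$ on $\Sigma$, and $U+T_s\cW_z=V$. The scheme $\cW\cap(\Sigma\times U)$ is smooth over $U$ at $(z,s)$, and by the last equality its tangent space there maps onto $T_z\Sigma$. So its component $\cW'$ through $(z,s)$ dominates both $U$ and $\Sigma$.

Let $\cK_U$ be the kernel of $U\otimes\cO_\Sigma\la\cQ_r$. This is a non-zero vector bundle with total space $\cY_U=\cY\times_VU$. Let $Z\subset\Sigma\times\PP^u$ be the bundle of lines in $\cK_U$ and let $\zeta$ be the hyperplane class of $\PP^u$. Then $Z$ is the zero scheme of a regular section of $\cQ_r\otimes\cO(\zeta)$. It has dimension $d=N+u-r$ and class
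$$
\sum_{i=0}^rc_i(\cQ_r\langle-H\rangle)\,(H+\zeta)^{r-i}.
$$
The twisted bundle $\cQ_r\langle-H\rangle$ is nef, its first Chern class is $F_r$, and $F-F_r$ is nef. Theorem \ref{morse}(2) therefore gives the following inequalities, in which the middle terms are computed on $\Sigma\times\PP^u$:
\begin{align*}
(F+\zeta)^d\cdot Z&\ \ge\ F^{N-r}\cdot\zeta^u\cdot H^r\ =\ e_r,\\
(F+\zeta)^{d-1}\cdot H\cdot Z&\ \le\ (F+H+\zeta)^{N+u}\ \le\ 3^{N+u}e_r.
\end{align*}
In the last step we used that each monomial in $F$, $H$, $\zeta$ is zero or one of the $e_i$. Since $q>d\,3^{N+u}$, Theorem \ref{morse}(1) shows that $q(F+\zeta)-H$ is big on $Z$. So for some $m$ there is a non-zero section $\omega_U\in H^0(\cY_U,\cL_m)$ which is a polynomial of degree $mq$ on the fibres of $\cK_U$.

As $s\in V_m$, base change provides a polynomial $g$ on $V$ with $g(s)\ne0$ and a section $\omega\in H^0(\cY,\cL_m)$ whose restriction to $\cY_U$ is $g\,\omega_U$. Let $(z',s')$ be a general point of $\cW'$. Then $g(s')\ne0$, because $\cW'$ dominates $U$. Also $\omega_U(z',\cdot)$ is a non-zero polynomial of degree $mq$, because $\cW'$ dominates $\Sigma$. So the restriction of $\omega(z',\cdot)$ to $\cK_{z'}\cap U$ vanishes to order at most $mq$ at $s'$, and the Claim follows.

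\medskip

For every $\mu\ge0$, the $\mu$-th derivative of $\omega$ along the fibres of the vector bundle $\cY\la\Sigma$ is a homomorphism $S^\mu\cK\la\cL_m$ of bundles on $\cY$. By Claim \ref{order}, for some $\mu\le mq$ it is non-zero at a point of $\cW$. It is then non-zero on a general curve $C$ of our family, and so
\begin{equation}\label{slope}
m(qF-H)\cdot C\ge\mu\cdot\mu_{\min}(\cK_{|C}).
\end{equation}

It remains to estimate this slope. We have an exact sequence
$$
0\la\cM\la\cK\la\cN\la0,
$$
where $\cN$ is the kernel of $\cE\la\cQ_r$. Let $\cN_{|C}/\cN'$ be a quotient bundle of rank $k\ge1$. Then $\cE_{|C}/\cN'$ has rank $k+r$, hence degree at least $(k+r)H\cdot C$. Subtracting the degree of $\cQ_r$ we find
$$
\deg(\cN_{|C}/\cN')\ge kH\cdot C-F_r\cdot C\ge-F\cdot C.
$$
Together with the hypothesis on $\cM$ this gives
$$
\mu_{\min}(\cK_{|C})\ge-F\cdot C-\frac1{2q}H\cdot C.
$$
Since $\mu\le mq$, inequality (\ref{slope}) now yields $(qF-H)\cdot C\ge-qF\cdot C-\frac12H\cdot C$. This says that $(4qF-H)\cdot C\ge0$, contradicting (\ref{bad}).
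\end{proof}

We can now fix the constants. Put
$$
q=q\Big(n,\,n\binom{2n}{n}\Big),\qquad\delta=\frac1{40qn^3},\qquad a_n=\frac{16}\delta,\qquad b_n=b(n,\delta).
$$

\begin{cor}\label{ample}
Let $X$ and $L$ be as in Theorem \ref{main} and let $1\le k,c\le n$. Take $\cE=\cP^k(L)^{\oplus c}$ and $V=H^0(X,\cO_X(L))^{\oplus c}$, and put
$$
G=\sum_{j=1}^n\big(c_1(\cQ_j)-jL\big).
$$
Then $10qG-L$ is ample on $\Fl_s$ for general $s\in V$.
\end{cor}

\begin{proof}
By Lemma \ref{jets} the hypotheses of Proposition \ref{flag} hold with $H=(1-3n\delta)L$. We have $F=G+3n\delta\binom{n+1}2L$, and so
$$
5qF-H=5qG-\Big(1-3n\delta-15qn\delta\binom{n+1}2\Big)L.
$$
The number in parentheses is at least $1/2$, and $L$ is nef on $\Fl$.
\end{proof}

\emph{Proof of Theorem \ref{main}.} Apply Corollary \ref{ample} with $k=n$ and $c=1$. Let $s\in V=H^0(X,\cO_X(L))$ be general and let $Y$ be its divisor, which is smooth and irreducible because $L$ is ample and free. By Theorem \ref{green} we have to exclude an entire curve $f:\C\la X$ whose image is either contained in $Y$ or disjoint from $Y$. Composing with the exponential we may assume that $f$ is not rational, so that $T(r)=T_f(r,L)$ satisfies $\log r=o(T(r))$.

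A trivialization of $f^*\cO_X(L)$ turns each $\sigma\in V$ into an entire function $g_\sigma$. We make the following choices.

\medskip

\emph{Case I: $f(\C)\subset Y$.} Take any trivialization, so that $g_s=0$. Put $\iota=0$, and choose $\sigma_0\in V$ with $g_{\sigma_0}\ne0$.

\emph{Case II: $f(\C)\cap Y=\emptyset$.} Take the trivialization for which $g_s=1$. Put $\iota=1$ and $\sigma_0=s$.

\medskip

For $t\in\C$ and $1\le j\le n$ consider the linear map
$$
V\la\C^j,\qquad\sigma\longmapsto\big(g_\sigma^{(\iota)}(t),\dots,g_\sigma^{(\iota+j-1)}(t)\big).
$$
It factors through the fibre of $\cP^n(L)$ at $f(t)$, and in both cases it kills $s$. If $f'(t)\ne0$ it is surjective, since $L$ separates $n$-jets. For such $t$ these maps define a point $\hat f(t)\in\Fl_s$ over $f(t)$.

The variety $\Fl$ is closed in the product of $X$ and the Grassmannians of quotients of $V$ of ranks $1,\dots,n$, and $\det\cQ_j$ is the $j$-th Pl\"ucker bundle. Fix a basis of $V$. The Pl\"ucker coordinates of the $j$-th component of $\hat f$ are the Wronskians
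$$
W=W\big(g^{(\iota)}_{\sigma_1},\dots,g^{(\iota)}_{\sigma_j}\big),
$$
with $\sigma_1,\dots,\sigma_j$ in the basis. These are entire functions, so $\hat f$ extends to a holomorphic map $\C\la\Fl_s$.

Put $h_\sigma=g_\sigma/g_{\sigma_0}$. Then $W=g_{\sigma_0}^j\,W(h^{(\iota)}_{\sigma_1},\dots,h^{(\iota)}_{\sigma_j})$. In Case I this is the homogeneity of the Wronskian, and in Case II it is trivial. Expanding the determinant we get
$$
|W|\le j!\,\Big(\max_\sigma|g_\sigma|\Big)^j\Big(\max_{\sigma,\ 0\le i\le n}\big|h_\sigma^{(i)}/h_\sigma\big|\Big)^j,
$$
where $\sigma$ runs over the elements of the basis with $g_\sigma\ne0$. Each $h_\sigma$ has characteristic function at most $T(r)+O(1)$. So (\ref{cartan}) and the lemma on the logarithmic derivative give
$$
T_{\hat f}(r,\det\cQ_j)\le jT(r)+o(T(r))
$$
outside a set of finite measure. Summing over $j$ we find that $T_{\hat f}(r,G)\le o(T(r))$ outside such a set. On the other hand $10qG-L$ is ample on $\Fl_s$, so that
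$$
10q\,T_{\hat f}(r,G)\ge T(r)-O(1).
$$
As $T(r)$ tends to infinity, this is a contradiction.
\qed

\section{Proof of Theorem \ref{cot}.}

Here the $n$ conditions that define $\Fl_s$ come from first order jets of several equations. Apply Corollary \ref{ample} with $k=1$ and the given $c$. Let $s=(s_1,\dots,s_c)\in V$ be general and let $Y$ be the common zero locus of the $s_i$, which is smooth of dimension $n-c$.

Let $\PP(\Omega_X)$ be the bundle of rank one quotients of $\Omega_X$, with tautological class $\xi$. Restricting jets to a tangent direction defines on $\PP(\Omega_X)$ a quotient $\mathcal{A}$ of $\cP^1(L)$, with an exact sequence
$$
0\la\cO(\xi+L)\la\mathcal{A}\la\cO(L)\la0.
$$
Since $2c\ge n$, for $1\le j\le n$ we can form a quotient of rank $j$ of the first $\lceil j/2\rceil$ summands of $\cP^1(L)^{\oplus c}$, namely
$$
\mathcal{A}^{\oplus i}\quad\text{if }j=2i,\qquad\qquad\mathcal{A}^{\oplus i}\oplus\cO(L)\quad\text{if }j=2i+1.
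$$
These quotients form a flag, and so they define a morphism $\phi:\PP(\Omega_X)\la\Fl$ over $X$. We have $\phi^*c_1(\cQ_j)=jL+\lfloor j/2\rfloor\xi$, and therefore $\phi^*G=\lfloor n^2/4\rfloor\xi$.

Each $s_i$ vanishes on $Y$, and its derivative vanishes in the directions tangent to $Y$. So its image in $\mathcal{A}$ vanishes on $\PP(\Omega_Y)$, and $\phi$ maps $\PP(\Omega_Y)$ into $\Fl_s$. It follows that $10q\lfloor n^2/4\rfloor\xi-L$ is nef on $\PP(\Omega_Y)$, that is,
$$
\Omega_Y\ge\frac1{10q\lfloor n^2/4\rfloor}\,L_{|Y}.
$$
Since $L$ is ample, $\Omega_Y$ is ample.
\qed

\end{document}
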